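\documentclass[11pt]{amsart}

\usepackage{enumerate}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{convention}[theorem]{Convention}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Map}{\operatorname{Map}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\renewcommand{\d}{\partial}

\begin{document}

\title[Five-holed spheres, Hurwitz moves, and finiteness of fillings]{Five-holed spheres, Hurwitz moves, \\ and finiteness of symplectic fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a contact 3-manifold supported by a planar open book with at most five binding components has finitely many minimal symplectic fillings, up to deformation. By examples of Baykur, five cannot be replaced by six. The proof uses a pencil of pseudoholomorphic spheres and the hyperbolicity of the pants graph to show that every mapping class of the five-holed sphere has finitely many positive factorizations up to Hurwitz moves.
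\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be a compact oriented surface with boundary. A \emph{positive factorization} of a mapping class $\phi\in\Map P$ is a tuple $(D_{c_1},\dots,D_{c_k})$ of right-handed Dehn twists about homologically essential curves whose product is $\phi$. Such a tuple describes a Lefschetz fibration over the disk, and the total space is a Stein filling of the contact manifold supported by the open book $(P,\phi)$ \cite{LP, AO, Gi}. The fibration is unchanged by \emph{Hurwitz moves}, which replace an adjacent pair $(g,h)$ in the tuple by $(ghg^{-1},g)$ or conversely. When $P$ has genus zero, a single open book accounts for all the fillings.

\begin{theorem}[Wendl \cite{We}, Niederkr\"uger--Wendl \cite{NW}] \label{wendl}
Let $(Y,\xi)$ be supported by an open book $(P,\phi)$ with $P$ planar. Then each minimal weak symplectic filling of $(Y,\xi)$ is deformation equivalent to the Lefschetz fibration of a positive factorization of $\phi$.
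\end{theorem}

The positive factorizations of a planar mapping class have bounded length \cite{Pl, Ka}, and it was conjectured that a planar contact manifold has only finitely many minimal fillings \cite{LW}, \cite[Problem 4.105]{K3}. Baykur \cite{Ba} recently disproved this with an open book whose page is the sphere with six holes. This leaves the question of how many binding components a counterexample needs. We prove that the conjecture holds for every page smaller than Baykur's, with no hypothesis on the monodromy.

\begin{theorem} \label{main}
Suppose that $(Y,\xi)$ is supported by a planar open book with at most five binding components. Then $(Y,\xi)$ has finitely many minimal weak symplectic fillings up to deformation equivalence. In particular, it has finitely many Stein fillings up to diffeomorphism.
\end{theorem}

\begin{cor} \label{six}
The least number of binding components of a planar open book whose contact manifold has infinitely many Stein fillings is six.
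\end{cor}

It also follows that the examples with six-holed pages in \cite{Ba, Oz} have binding number exactly six, in the sense of \cite{EO}. Theorem \ref{main} is a consequence of the following statement about the mapping class group.

\begin{theorem} \label{hurwitz}
Every mapping class of the five-holed sphere has finitely many positive factorizations up to Hurwitz moves.
\end{theorem}

Finiteness of fillings was previously known for particular families of planar manifolds, usually through a classification. Examples include lens spaces \cite{McD, Li, PV, Ka} and certain open books with four-holed pages \cite{KL}. The closest precedent for Theorem \ref{hurwitz} is Orevkov's theorem that a 3-braid has finitely many quasipositive factorizations up to Hurwitz moves \cite{Or}. The group of 3-braids, like the mapping class group of the four-holed sphere, is virtually free modulo its center. With one more strand, or one more hole, this is no longer so, and Orevkov's theorem does fail for 4-braids, as Baykur and Van Horn-Morris showed \cite{BV}. Theorem \ref{hurwitz} says that finiteness survives at this level if the factors are Dehn twists instead of half-twists.

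The infinite families in \cite{BV, Ba} are produced by \emph{partial conjugation}. One finds a block of consecutive factors whose product fixes a curve $c$, and conjugates the block by powers of $D_c$. On the total space this is a Luttinger surgery, cf.\ \cite{ADK, Ba}. Our proof has two parts. In Section \ref{sec-pencil} we show that on the five-holed sphere every such partial conjugation is a sequence of Hurwitz moves. In Section \ref{sec-short} we use partial conjugations to bring a factorization into a finite list. The first part is analytic and relies on positivity of the twists, while the second is coarse geometry in the pants graph.

\section{Partial conjugations and pencils of spheres} \label{sec-pencil}

From now on, $P$ is the five-holed sphere, $S$ is the sphere with five punctures, labeled $1,\dots,5$, and $G$ is the pure mapping class group of $S$. The natural map $\Map P\to G$ is onto, and its kernel is the central subgroup generated by the boundary twists. We refer to \cite{FM} for this and other basic facts.

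\begin{convention}
Mapping classes are composed as functions, and loops are multiplied so that monodromy is a homomorphism. A curve in $S$ means an isotopy class of simple closed curves with two punctures on one side and three on the other. The pair of punctures is called the type of the curve.
\end{convention}

There are ten types, and each type is one $G$-orbit. Distinct disjoint curves enclose disjoint pairs, so two distinct curves of the same type always cross. We begin by passing from $P$ to $S$.

\begin{lemma} \label{reduce}
Theorem \ref{hurwitz} holds provided that, for every $\phi\in G$ and every $k$, the factorizations of $\phi$ into $k$ positive Dehn twists in $G$ form finitely many Hurwitz classes.
\end{lemma}

\begin{proof}
We bound the length by counting multiplicities, following Plamenevskaya and Van Horn-Morris \cite{PV}; see also \cite{Pl, Ka}. For two boundary components $i,j$ of $P$, cap off the other three with disks to get an annulus. This defines a homomorphism $m_{ij}:\Map P\to\ZZ$, which takes $D_c$ to $1$ if $c$ separates $i$ from $j$, and to $0$ otherwise. Every essential curve separates some pair, so a positive factorization of $\psi\in\Map P$ has at most $\sum m_{ij}(\psi)$ factors.

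Boundary twists are central, so Hurwitz moves bring them to the end of the tuple, where they form one of finitely many possible words. The remaining factors are given by a tuple of curves in $S$ whose twists multiply to the image of $\psi$ in $G$. Hurwitz moves act on tuples of curves in the same way for both groups.
\end{proof}

The rest of this section is devoted to the following proposition.

\begin{prop} \label{rotate}
Suppose that $D_{c_1}\cdots D_{c_k}\in G$ fixes a curve $c$. Then the tuple $(D_{c_1},\dots,D_{c_k})$ is Hurwitz equivalent to its conjugate by $D_c$.
\end{prop}

To prove it, we represent a factorization by an arrangement of graphs, much as in \cite{PS}. Let $\DD$ be the closed unit disk. A \emph{nodal configuration} consists of five smooth maps $\sigma_1,\dots,\sigma_5:\DD\to\CP$ whose graphs are disjoint, except over finitely many interior points $z_1,\dots,z_k$. Over each $z_j$ we require that exactly one pair of graphs meet, transversally and positively. Identify $S$ with the complement of the points $\sigma_p(1)$. The motion of the five points then defines a monodromy $\pi_1(\DD\setminus\{z_j\},1)\to G$. A loop around a node goes to the positive twist about a curve enclosing the two colliding points, so a system of arcs from $1$ to the $z_j$ gives a positive factorization. Different systems of arcs give Hurwitz equivalent factorizations.

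Along a loop of nodal configurations, the points $z_j$ trace out a braid, and the points $\sigma_p(1)$ trace out an element $\psi\in G$. Carrying a system of arcs along the braid, we see that the factorization is Hurwitz equivalent to its conjugate by $\psi$. Thus it is enough to find a loop with $\psi=D_c^{\pm1}$.

\begin{example} \label{lines}
Let $\sigma_1=0$, $\sigma_2=1$, $\sigma_3=10z$, $\sigma_4=10z+3$, $\sigma_5=\infty$, and write $y$ for the fiber coordinate. There are four nodes. The circle $c=\{|y|=2\}$ crosses all four vanishing cycles, but it is fixed by the total monodromy, since no $\sigma_p$ meets it over $\d\DD$. Replacing $\sigma_2$ by the constant $e^{i\theta}$, $0\le\theta\le2\pi$, gives a loop of nodal configurations with $\psi=D_c^{\pm1}$.
\end{example}

In general we will again move $\sigma_2$ once around $\sigma_1$, with a pencil of pseudoholomorphic curves in place of the constant maps. Let $n_{pq}$ be the number of the curves $c_1,\dots,c_k$ of type $\{p,q\}$. Relabel the punctures so that $c$ has type $\{1,2\}$. After interchanging $1$ and $2$ if necessary, we have $n_{25}\ge n_{15}$, and therefore
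\[
m=n_{12}+n_{25}-n_{15}\ \ge\ 0 .
\]
Let $U=\{|y|>3\}\cup\{\infty\}$.

\begin{lemma} \label{model}
The tuple in Proposition \ref{rotate} comes from a nodal configuration such that
\begin{enumerate}[(a)]
\item all $\sigma_p$ are holomorphic near $\d\DD$ and near each $z_j$;
\item $\sigma_1\equiv0$, and $\sigma_2(z)=z^r$ near $\d\DD$ for some $r\in\ZZ$;
\item $\sigma_3,\sigma_4,\sigma_5$ map $\d\DD$ into $U$, and $c$ is the circle $|y|=2$ in the fiber over $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $z=1$, place the punctures at $0$, at $1$, and at three points of $U$, so that $c$ is the required circle. Choose $k$ small disks in $\DD$, centered at points $z_j$ and joined to $1$ by a system of arcs. Over the $j$-th arc, move the punctures by an isotopy of $\CP$ that fixes $0$ and shrinks the twice-punctured disk bounded by $c_j$ to a small round disk. Over the $j$-th small disk, let one of these two punctures (not the first puncture) be an affine function of $z$ that meets its partner at $z_j$, and keep the other four constant. Extend over $\DD$ by retracting onto the arcs and small disks, and smooth the result. We get a nodal configuration with the given monodromy and with $\sigma_1\equiv0$.

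Over $\d\DD$, the maps $\sigma_2,\dots,\sigma_5$ form a pure 4-braid in the plane $\CP\setminus\{0\}$. The pure 4-braid group maps onto $G$, and the kernel is generated by the full rotation $y\mapsto e^{i\theta}y$. The stabilizer of $c$ in $G$ is the image of the pure 3-braid group supported in $U$. Hence the boundary braid is the product of a braid in $U$ and a power of the full rotation. It is therefore homotopic to a loop satisfying (b) and (c), which we may take to be real analytic. Insert the homotopy in a collar of $\d\DD$, and use the holomorphic extension of the real analytic loop on a thinner collar.
\end{proof}

The five graphs are disjoint wherever they are not holomorphic. So we can choose a $(0,1)$-form $\nu$ on $\DD$, with values in vector fields on $\CP$, that vanishes near $\d\DD$ and near the $z_j$ and satisfies $\bar\d\sigma_p=\nu(z,\sigma_p(z))$ for all $p$. The formula
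\[
J(u,v)=(iu,\ iv+2\nu(iu))
\]
defines an almost complex structure on $\DD\times\CP$. The graph of a map $s$ is $J$-holomorphic exactly when $\bar\d s=\nu(z,s(z))$. Since $J$ is standard near $\d\DD\times\CP$, it extends to $\CP\times\CP$ so that the involution
\[
\tau(z,y)=(1/\bar z,\ 1/\bar y)
\]
is antiholomorphic. The projection to the $z$-sphere is holomorphic, and $J$ is tamed by a product symplectic form that gives the $z$-sphere large enough area.

By (b), the reflection $\tau$ extends $\sigma_2$ to a smooth map $f:\CP\to\CP$ with $J$-holomorphic graph. We claim that $\deg f=m$. Counting zeros with signs, the degree is the number of zeros of $\sigma_2$ in $\DD$ plus the number of its poles in $\DD$. The first number is $n_{12}$. For the second, deform $\sigma_5$, keeping its boundary values in $U$, until it equals $\infty$ on $\d\DD$. Its graph is then homologous rel boundary to $\DD\times\{\infty\}$ plus some number $j$ of fibers. Intersecting with $\sigma_1$ gives $j=n_{15}$, and intersecting with $\sigma_2$ shows that $\sigma_2$ has $n_{25}-n_{15}$ poles. This proves the claim.

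Choose $m$ distinct points in the interior of $\DD$, different from the $z_j$. Let $Q$ be the set of $2m$ points formed by these and their reflections. Let $\MM$ be the space of maps $s:\CP\to\CP$ of degree $m$ that have $J$-holomorphic graph and agree with $f$ on $Q$. The next lemma is a version of the pencil arguments of Gromov and McDuff \cite{Gr, McD}. We give the proof because $J$ is not generic.

\begin{lemma} \label{pencil}
The space $\MM$ is a smooth surface, and for every $z\notin Q$ the evaluation $s\mapsto s(z)$ is an injective local diffeomorphism $\MM\to\CP$. For $z=1$, its image is the complement of a finite set $E$. Write $s_w$ for the element of $\MM$ with $s_w(1)=w$. Then there is an open annulus $V$ containing the unit circle such that $\frac12<|s_w|<2$ on $\d\DD$ for all $w\in V\setminus E$.
\end{lemma}

\begin{proof}
Graphs of maps of degrees $p$ and $q$ have intersection number $p+q$. If they are distinct and $J$-holomorphic, they meet in at most $p+q$ points, by positivity of intersections \cite{MS}. In particular, two distinct elements of $\MM$ agree only on $Q$, which proves injectivity.

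Transversality is automatic, as in \cite{HLS}. The linearized equation at $s\in\MM$ is a real-linear Cauchy--Riemann operator on $s^*T\CP$, a line bundle of degree $2m$, so its real index is $4m+2$. By the similarity principle, a nonzero element of the kernel has at most $2m$ zeros. Evaluation at the $2m+1$ points of $Q\cup\{z\}$ thus embeds the kernel in a space of real dimension $4m+2$. It follows that the operator is onto and that this evaluation is an isomorphism. The first assertion now follows from the implicit function theorem.

By Gromov compactness \cite{MS}, every sequence in $\MM$ has a subsequence whose graphs converge to a stable curve. The projection to the $z$-sphere is holomorphic of degree one. So the limit consists of fibers of some total multiplicity $l\ge0$ and the graph of a map $s'$ of degree $m-l$, and the convergence is smooth away from those fibers. If $l=0$, then $s'\in\MM$. Otherwise, let $Q'\subset Q$ be the set of points of $Q$ lying under the fibers, so that $|Q'|\le l$. The maps $s'$ and $f$ are distinct and agree on $Q\setminus Q'$, whence $2m-|Q'|\le 2m-l$. Thus $|Q'|=l$, and all the fibers in the limit lie over $Q$.

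Now let $s'\ne s''$ be two limit maps, with sets $Q'$ and $Q''$, where the set is empty for an element of $\MM$. They agree on $Q\setminus(Q'\cup Q'')$, and their intersection number is $2m-|Q'|-|Q''|$. So they agree nowhere else, and $Q'\cap Q''=\emptyset$. Hence there are only finitely many limit maps outside $\MM$, and every limit map is determined by its value at $1$. Let $E$ be the set of values at $1$ of the limit maps outside $\MM$. The image of $\MM$ is nonempty, open and closed in the connected set $\CP\setminus E$, so it is the whole set.

Since no bubbling occurs over $\d\DD$, the same argument shows that $w\mapsto s_w|_{\d\DD}$ extends continuously to all $w\in\CP$. If $|w|=1$ and $w\notin E$, the reflection of $s_w$ by $\tau$ lies in $\MM$ and takes the value $w$ at $1$, so it equals $s_w$. This means that $|s_w|=1$ on $\d\DD$. By continuity the same holds for all $w$ on the unit circle, and any thin enough annulus $V$ will do.
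\end{proof}

\begin{proof}[Proof of Proposition \ref{rotate}]
For $w\in V\setminus E$, consider the configuration
\[
\Sigma_w=(\sigma_1,\ s_w|_{\DD},\ \sigma_3,\ \sigma_4,\ \sigma_5).
\]
Its graphs are disjoint over $\d\DD$, and $\Sigma_1$ is the original configuration. At a point where $s_w=\sigma_p$, with $p\ne2$, both maps satisfy the same equation, so $ds_w-d\sigma_p$ is complex linear. It is therefore either zero or an orientation-preserving isomorphism. Consequently $\Sigma_w$ is nodal unless one of the following happens:
\begin{enumerate}[(i)]
\item $s_w(z_j)=\sigma_p(z_j)$ for some $p\ne2$ and some $z_j$ over which two of the four fixed graphs meet;
\item $s_w(z)=\sigma_p(z)$ and $ds_w(z)=d\sigma_p(z)$ for some $p\ne2$ and some $z$.
\end{enumerate}
Since $z_j\notin Q$, Lemma \ref{pencil} shows that (i) occurs for only finitely many $w$.

For (ii), fix $p\neq 2$. The equation $s_w(z)=\sigma_p(z)$ has no solutions with $z\in Q\cap\DD$, because there $s_w=\sigma_2\ne\sigma_p$. By Lemma \ref{pencil} and the implicit function theorem, its solutions with $w\in V\setminus E$ are the pairs $w=u(z)$, for a smooth function $u$ on an open subset of the interior of $\DD$. Differentiating $s_{u(z)}(z)=\sigma_p(z)$, we find that $du=0$ at any point where (ii) holds. The corresponding number $|w|$ is then a critical value of $|u|$. By Sard's theorem, these numbers form a set of measure zero.

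Thus, for almost every $\lambda$ near $1$, the circle $|w|=\lambda$ avoids $E$ and consists of nodal configurations. Being nodal is an open condition, so if $\lambda$ is close enough to $1$, the same is true of the segment from $1$ to $\lambda$. Let $w$ run along this segment, once around the circle, and back. In the fiber over $1$, the second puncture travels once around the first inside $c$, while the others stay fixed. This loop has $\psi=D_c^{\pm1}$.
\end{proof}

For $g\in G$, let $Z(g)$ be the subgroup generated by $g$ and by the twists about all curves fixed by $g$. Every element of $Z(g)$ commutes with $g$.

\begin{cor} \label{block}
Suppose that a block of consecutive factors in a positive factorization in $G$ has product $g$. Then conjugating the block by an element of $Z(g)$ does not change the Hurwitz class of the factorization.
\end{cor}

\begin{proof}
It suffices to check the generators. Conjugation by $g^{\pm1}$ is the Hurwitz action of the full twist on the block, and Proposition \ref{rotate} handles the Dehn twists.
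\end{proof}

\begin{remark}
The number five enters through the fact that every curve in $S$ encloses a pair of punctures. This lets us represent each twist by a double point, and double points persist when $\sigma_2$ moves. In Baykur's example \cite{Ba}, the conjugating curve also encloses two holes, but two of the vanishing cycles divide the six holes into triples. Each of the two graphs that we might try to move passes through a triple point, which the motion would break up.
\end{remark}

\section{Short factorizations and the pants graph} \label{sec-short}

We now show that each Hurwitz class contains a factorization of bounded size. Put the five punctures on the equator of $S$, and join each pair by a chord of the upper hemisphere. Let $\CC$ be the set of the ten curves surrounding these chords. It contains one curve of each type. Its members fill $S$, any two of them meet in at most four points, and their twists generate $G$. Let $X$ be the Cayley graph of $G$ for the infinite generating set
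\[
\{D_a^n : a\in\CC,\ n\ne0\},
\]
with $G$ acting on the left. We will first bound the number of syllables $D_a^n$ needed to write down a factorization, and then their exponents.

Recall that the pants graph $\PP$ has a vertex for each pair of distinct disjoint curves in $S$. Two vertices are adjacent if they share a curve and their other curves meet twice. The group $G$ acts on $\PP$ with finitely many orbits of edges. The stabilizer of a vertex is generated by two commuting twists, so it is bounded in $X$. Conversely, all the powers of $D_a$ fix a common vertex of $\PP$. It follows that an orbit map $X\to\PP$ is a quasi-isometry. Brock and Farb proved that the pants graph of the five-punctured sphere is Gromov hyperbolic \cite{BF}; see also \cite[Theorem 5.1]{Be}. We fix an integer $\delta$ such that geodesic triangles in both $X$ and $\PP$ are $\delta$-thin, meaning that points identified in the comparison tripod are at most $\delta$ apart.

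\begin{lemma} \label{almostfixed}
For every positive integer $\epsilon$ there is a number $R(\epsilon)$ with the following property. If $g\in G$ moves two vertices $x,y$ of $X$ by at most $\epsilon$, then $d(x,zy)\le R(\epsilon)$ for some $z\in Z(g)$.
\end{lemma}

The proof requires some facts about subsurface projections, due to Masur and Minsky \cite[Section 2]{MM2}. For a curve $c$, the vertices of $\PP$ that contain $c$ span a copy $F_c$ of the Farey graph, namely the curve graph of the three-punctured disk bounded by $c$. The twists about curves in this disk generate a group with finitely many orbits of vertices in $F_c$. Projection to the disk gives a coarsely Lipschitz retraction $\PP\to F_c$, equivariant under the stabilizer of $c$.

There is also a \emph{twisting function} $t_c$, defined on the curves that cross $c$. Its value on $\alpha$ is the algebraic intersection number, in the compactified annular cover corresponding to $c$, of a lift of $\alpha$ crossing the annulus with a fixed reference arc. For a constant $C$ independent of $c$, and for all $n\in\ZZ$, we have
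\begin{align}
|t_c(\alpha)-t_c(\beta)|&\le C &&\text{if $\alpha$ and $\beta$ meet at most four times}, \label{t1}\\
|t_c(D_c^n\alpha)-t_c(\alpha)-n|&\le C, \label{t2}\\
|t_c(D_b^n\alpha)-t_c(\alpha)|&\le C &&\text{if $b\ne c$ is disjoint from $c$}. \label{t3}
\end{align}
(For \eqref{t3}, note that $D_b$ preserves algebraic intersection numbers in the annular cover and fixes some curve that crosses $c$.)

\begin{proof}[Proof of Lemma \ref{almostfixed}]
By the equivariant quasi-isometry, it is enough to prove the statement in $\PP$. The group $G$ is torsion-free and preserves types. By the Nielsen--Thurston classification, there are three cases.

(i) The element $g$ is trivial. Then $Z(g)=G$, which acts coboundedly.

(ii) The element $g$ is pseudo-Anosov on $S$, or it fixes a curve $c$ and is pseudo-Anosov on the three-punctured disk bounded by $c$. We claim that the stable translation length of $g$ in $\PP$ is at least a universal constant $\eta>0$. In the first situation, this holds in the curve graph of $S$ by \cite{MM1}, and $\PP$ maps to that graph by a coarsely Lipschitz equivariant map. In the second, we use the retraction to $F_c$. There the translation length is at least $1$, because the $g$-translates of a Farey edge crossing the axis of $g$ are nested and pairwise have no common vertex.

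Hence $\eta|n|\le d(x,g^nx)\le\epsilon|n|$ for all $n$, and likewise for $y$. The two orbits are uniform quasigeodesics with the same endpoints. By the Morse lemma, $x$ is at bounded distance from some $g^ny$.

(iii) The element $g$ is a nontrivial multitwist. Let $o$ be a vertex of $\PP$ containing its twisting curves, and let $c$ be one of the twisting curves. We first bound the distance from $x$ to $F_c$. Fix an integer $n>(\delta+3)C$. If $d(o,x)\le n\epsilon$, we are done, since $o\in F_c$. Otherwise, let $p$ be the vertex at distance $n\epsilon$ from $x$ on a geodesic $[o,x]$. Since $g^no=o$ and $d(x,g^nx)\le n\epsilon$, thinness gives $d(p,g^np)\le\delta$.

Suppose that a geodesic from $p$ to $g^np$ misses $F_c$. Then each of its vertices contains a curve crossing $c$. If $\alpha$ is such a curve in $p$, then \eqref{t1} gives $|t_c(g^n\alpha)-t_c(\alpha)|\le(\delta+1)C$. But \eqref{t2} and \eqref{t3} show that this quantity is at least $n-2C$, a contradiction. So $d(x,F_c)\le n\epsilon+\delta$, and the same holds for $y$.

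If $g$ is a power of $D_c$, then $Z(g)$ contains all twists about curves disjoint from $c$. It thus acts coboundedly on $F_c$, and the lemma follows. Otherwise $o=\{c,c'\}$ and $g$ twists about both curves, so $x$ is close to a vertex $v\in F_c$ and to a vertex $v'\in F_{c'}$. The retraction to $F_c$ fixes $v$. It takes $v'$ close to $o$, because $v'$ contains $c'$. So $x$ is at bounded distance from $o$. The same is true of $y$, and we can take $z=1$.
\end{proof}

Fix $\phi\in G$, an integer $k\ge1$, and a word for $\phi$ with $L$ syllables. All bounds below depend only on these data. Let $\mathcal H$ be a Hurwitz class of factorizations of $\phi$ into $k$ positive twists.

Let $B$ be a disk with $k$ holes and a base point $*$ on its outer boundary. Let $\tilde B$ be the universal cover, with base point $\tilde *$. We say that a homomorphism $\rho:\pi_1(B,*)\to G$ \emph{belongs to} $\mathcal H$ if it takes the basis given by one, and hence any, system of arcs from $*$ to the holes to a tuple in $\mathcal H$. A \emph{labeled tree} is a triple $(\rho,\Theta,h)$ as follows.
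\begin{itemize}
\item The homomorphism $\rho$ belongs to $\mathcal H$.
\item $\Theta\subset B$ is an embedded trivalent tree that meets $\d B$ exactly in its leaves. These are $*$ and one point on the boundary of each hole.
\item $h$ is a $\rho$-equivariant map from the preimage $\tilde\Theta\subset\tilde B$ to $X$, with $h(\tilde*)=1$. It takes vertices to vertices and edges to edge paths. We allow the paths to pause at vertices of $X$, and insert pauses freely.
\item Let $v\in\tilde\Theta$ lie over a leaf at a hole, and let $\gamma_v$ be the positive generator of the stabilizer of the boundary line through $v$. Then $\rho(\gamma_v)=h(v)D_ah(v)^{-1}$ for some $a\in\CC$.
\end{itemize}
Labeled trees exist, because $\CC$ meets every orbit of curves. A segment of $\Theta$ whose lifts map onto single edges of $X$ will be called a \emph{syllable}, and the \emph{length} of a labeled tree is the number of its syllables.

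Cutting $B$ along $\Theta$ gives a disk $\Delta$, which we identify with one of its lifts. The map $h$ extends to a closed edge path $\d\Delta\to X$. The arc around a hole goes to the edge between $h(v)$ and $h(v)D_a$, and the outer arc goes to a translate of the path that spells $\phi$. We call these $k+L$ edges \emph{fixed}. The rest of $\d\Delta$ consists of two \emph{sides} for each of the $2k-1$ edges of $\Theta$.

Next we describe partial conjugation in these terms. Let $\gamma$ be an oriented simple closed curve in the interior of $B$. For a component $\ell$ of its preimage in $\tilde B$, let $g_\ell$ generate the stabilizer of $\ell$. Suppose that we are given elements $z_\ell\in Z(\rho(g_\ell))$ with $z_{g\ell}=\rho(g)z_\ell\rho(g)^{-1}$ for all deck transformations $g$. For $x\in\tilde B$ not over $\gamma$, set
\[
A(x)=z_{\ell_1}^{\pm1}\cdots z_{\ell_r}^{\pm1}.
\]
Here $\ell_1,\dots,\ell_r$ are the components crossed in turn by a path from $\tilde*$ to $x$, and the sign is $+$ for a crossing from right to left. Put
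\[
\rho'(g)=A(g\tilde*)\rho(g),\qquad h'(x)=A(x)h(x).
\]
The identity $A(gx)\rho(g)=\rho'(g)A(x)$ shows that $\rho'$ is a homomorphism and that $h'$ is $\rho'$-equivariant. Choose a system of arcs in which the arcs to the holes inside $\gamma$ are consecutive and cross $\gamma$ once, in parallel, while the other arcs miss $\gamma$. In this basis, $\rho'$ is obtained from $\rho$ by conjugating one block by some $z_\ell^{\pm1}$. By Corollary \ref{block}, $\rho'$ belongs to $\mathcal H$.

The condition at the leaves is preserved, since $A$ is constant along each boundary line of $\tilde B$. Syllables that miss $\gamma$ are merely translated. So we obtain a new labeled tree once we redefine $h'$ on the segments of $\Theta$ crossed by $\gamma$. We call this operation \emph{bending} along $\gamma$.

The next lemma adapts the shortening method used for quadratic equations and surface groups in hyperbolic groups \cite{Ol, RS}.

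\begin{lemma} \label{length}
There is a constant $N_0$, independent of $\mathcal H$, such that $\mathcal H$ has a labeled tree of length at most $N_0$.
\end{lemma}

\begin{proof}
Take a labeled tree of minimal length. Each edge then maps to a geodesic, so $\d\Delta$ maps to a geodesic polygon with at most $5k+L$ sides, counting the fixed edges. Every point on one of them is within $(5k+L)\delta$ of the union of the others. Put $\epsilon=(5k+L)\delta+L+2$.

Let $e$ be an edge of $\Theta$, and let $\tilde e$ and $g\tilde e$ be its two sides in $\d\Delta$. Suppose that $p\in\tilde e$ maps to a vertex at distance more than $\epsilon$ from both ends of $h(\tilde e)$. We claim that
\begin{equation} \label{moved}
d(h(p),\rho(g)h(p))\le2\epsilon .
\end{equation}
By the choice of $\epsilon$, there is a point $q$ on a side other than $\tilde e$ such that $h(q)$ is a vertex within $\epsilon$ of $h(p)$. Using pauses, we may assume that $q$ is interior to its side and that $p$ and $q$ have different images in $\Theta$. Join $p$ to $q$ by an arc across $\Delta$, map this arc to a geodesic, and add its image in $B$ to $\Theta$. The resulting graph has exactly one cycle.

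If $q$ does not lie over $e$, the cycle contains one of the two parts into which $p$ divides $e$. That part has more than $\epsilon$ syllables. Deleting it and erasing bivalent vertices gives a shorter labeled tree, which is impossible. Hence $q=gq'$ with $q'\in\tilde e$, and the cycle contains the segment from $p$ to $q'$. Deleting this segment also gives a labeled tree, so $d(h(p),h(q'))\le\epsilon$ by minimality. As $h(q)=\rho(g)h(q')$, this proves \eqref{moved}.

Now suppose that $e$ has more than $2\epsilon+2$ syllables, and let $p_1,p_2\in\tilde e$ lie $\epsilon+1$ syllables from its two ends. By \eqref{moved} and Lemma \ref{almostfixed}, there is $z\in Z(\rho(g))$ with $d(h(p_1),zh(p_2))\le R(2\epsilon)$. Let $\gamma$ be a simple closed curve that crosses $\Theta$ exactly once, between $p_1$ and $p_2$, oriented so that $p_1$ is on its right. The stabilizer of the lift $\ell$ crossing $\tilde e$ is generated by $g$. Set $z_\ell=z$. This choice extends equivariantly to the other lifts, because $z$ commutes with $\rho(g)$.

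Bending along $\gamma$ gives $h'(p_1)=A(p_1)h(p_1)$ and $h'(p_2)=A(p_1)zh(p_2)$. We can therefore relabel the segment from $p_1$ to $p_2$ with at most $R(2\epsilon)$ syllables, while the rest of the tree keeps its length. By minimality, $e$ has at most $R(2\epsilon)+2\epsilon+2$ syllables. Since there are $2k-1$ edges, the lemma follows.
\end{proof}

An oriented edge of $X$ runs from some $x$ to $xD_a^n=D_{x(a)}^nx$. We call $x(a)$ its \emph{curve} and $n$ its \emph{exponent}. Reversing the edge keeps the curve and changes the sign of the exponent.

\begin{lemma} \label{exponents}
There is a constant $N_1$, independent of $\mathcal H$, such that $\mathcal H$ has a labeled tree of length at most $N_0$ in which every exponent has absolute value at most $N_1$.
\end{lemma}

\begin{proof}
Among the labeled trees of length at most $N_0$, choose one for which the sum of the absolute values of the exponents is minimal. The closed path $\d\Delta\to X$ has at most $N=2N_0+k+L$ edges. We read their exponents going counterclockwise around $\Delta$.

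We first show that the exponents nearly cancel. For a curve $c$ and $x\in G$, put $t_c(x)=t_c(x(a))$, where $a\in\CC$ is chosen so that $x(a)$ crosses $c$. By \eqref{t1}, another choice changes the value by at most $C$. Consider an edge with curve $b$ and exponent $n$. By \eqref{t1}--\eqref{t3}, the change in $t_c$ along it is $n$ if $b=c$ and $0$ if $b\neq c$, with an error of at most $3C$. Moreover, if $b$ crosses $c$, then the values of $t_c$ at both ends of the edge are within $C$ of $t_c(b)$. Setting $K=3C(N+1)$, we conclude:
\begin{itemize}
\item[($*$)] Let $I$ be either all of $\d\Delta$, or an interval between two edges that have the same curve $b$, where $b$ crosses $c$. Then the exponents of the edges in $I$ with curve $c$ have sum at most $K$ in absolute value.
\end{itemize}

Fix one of the ten types, and mark the edges of $\d\Delta$ whose curves have this type. Recall that any two distinct curves of this type cross. We partition the marked edges into \emph{packets}, removing one packet at a time. At each stage, divide the remaining marked edges, in their cyclic order, into maximal runs with a common curve. If no curve occurs in two runs, let $I=\d\Delta$. Otherwise, among the intervals bounded by two different runs with the same curve, let $I$ be one that contains the fewest runs. Then $I$ contains at least one run, and the curves of the runs in $I$ differ from each other and from the curve of the two bounding runs. In either case, remove any run in $I$ and make it the next packet.

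Each packet lies in an interval that contains no edge of a later packet. This has two consequences. First, if we draw $\Delta$ as a round disk and represent each marked edge by its midpoint, the packets have disjoint convex hulls. Second, every earlier packet lies either inside or outside the interval $I$ used at a given stage. So, if the new packet has curve $c$, the edges in $I$ with curve $c$ consist of this packet and some whole earlier packets. By ($*$) and induction, the exponents in each packet have sum at most $2^NK$ in absolute value.

Now we construct a graph $\Gamma$ embedded in $B$. Place a vertex in the convex hull of each packet, pushed slightly into the interior of $\Delta$, and join it to the midpoints of those edges in the packet that are not fixed. A syllable of $\Theta$ of the chosen type appears twice on $\d\Delta$, with opposite exponents $n$ and $-n$. The two corresponding segments join up to form an edge of $\Gamma$. Give this edge the weight $|n|$, and orient it so that it leaves $\Delta$ through the occurrence with positive exponent. At each vertex of $\Gamma$, the total outgoing weight and the total incoming weight differ by at most
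\[
M=2^NK+K',
\]
where $K'$ is the sum of the absolute values of the exponents of the fixed edges.

We claim that $\Gamma$ has no directed cycle. If it has one, then it has an embedded one, which is an oriented simple closed curve $\gamma\subset B$. Let $\ell$ be a lift of $\gamma$. Within each translate of $\Delta$, it runs between two edges of the same packet. So all the lifted syllables crossed by $\ell$ have the same curve $c_\ell$, and $c_{g\ell}=\rho(g)(c_\ell)$ for all $g$. In particular $\rho(g_\ell)$ fixes $c_\ell$, and we may bend along $\gamma$ with $z_\ell=D_{c_\ell}^{-1}$.

A syllable crossed by $\ell$, read from the right of $\ell$ to its left, has a positive exponent $n$. It runs from some $x$ to $D_{c_\ell}^nx$. After bending, its endpoints are $Ax$ and $AD_{c_\ell}^{n-1}x$ for some $A\in G$, so we can relabel it with exponent $n-1$, or by a pause if $n=1$. All other exponents are unchanged. This contradicts minimality and proves the claim.

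Finally, take any edge of $\Gamma$, and let $W$ be the set of vertices that can be reached from its head by directed paths, including the head itself. No edge leaves $W$, and the tail of our edge is not in $W$. Its weight is therefore at most the net weight entering $W$, which is at most $NM$. This argument applies to each of the ten types, so we can take $N_1=NM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hurwitz}]
Given $\mathcal H$, choose a labeled tree as in Lemma \ref{exponents}. Let $v_1,\dots,v_k$ be the leaves other than $\tilde*$ of the lift of $\Theta$ through $\tilde*$, in their planar order. Arcs that follow $\Theta$ from $*$ to the holes give the factorization
\[
\bigl(h(v_1)D_{a_1}h(v_1)^{-1},\ \dots,\ h(v_k)D_{a_k}h(v_k)^{-1}\bigr)\in\mathcal H,\qquad a_i\in\CC .
\]
Each $h(v_i)$ is a product of at most $N_0$ elements $D_a^n$ with $a\in\CC$ and $|n|\le N_1$. There are finitely many such tuples, so there are finitely many classes $\mathcal H$. Lemma \ref{reduce} completes the proof.
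\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{six}]
A positive stabilization along an arc with both ends on the same boundary component keeps the page planar and adds one boundary component. So we may assume that the page is the five-holed sphere. By Theorem \ref{wendl}, every minimal weak filling is deformation equivalent to the Lefschetz fibration of a positive factorization of the monodromy. By Theorem \ref{hurwitz}, there are finitely many such fibrations up to isomorphism. A Lefschetz fibration determines its compatible symplectic structure up to deformation \cite{Go, LVW}, and Theorem \ref{main} follows. The corollary follows by combining this with \cite[Theorem 1]{Ba}, which provides a six-holed example with infinitely many pairwise non-homeomorphic Stein fillings.
\end{proof}

\section{Concluding remarks}

Our result can also be read as a statement about braids. The square of a half-twist in the 4-strand braid group maps to a Dehn twist in $G$, and it is determined by the twisting curve. The argument above therefore shows that a pure 4-braid has finitely many factorizations into squares of positive half-twists, up to Hurwitz moves. By \cite{BV}, the word ``squares'' cannot be omitted for 4-braids. With half-twists, the five points no longer move along single-valued graphs, and there need not be a graph that can be put into a pencil.

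We have not tried to count the fillings. The constants $N_0$ and $N_1$ come from hyperbolicity and are presumably far from optimal. Moreover, different Hurwitz classes may give diffeomorphic fillings.

Both parts of the proof use the number of holes. With six holes, Proposition \ref{rotate} is false by \cite{Ba}, and the pants graph is no longer hyperbolic \cite{BF}. It would be useful to know which monodromies of the six-holed sphere have infinitely many Hurwitz classes of positive factorizations.

\end{document}
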